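\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\def\Crit{\mathcal C}
\def\NL{\mathcal N}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Sharp rates of mixing in one-dimensional dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study topologically exact multimodal maps whose derivatives $D_n$ along the critical orbits tend to infinity. When mixing is subexponential, the optimal rate of decay of correlations is $\theta_n^{1+o(1)}$, where $\theta_n$ is the length of the longest interval that does not cover the phase space after $n$ iterates. Growth $D_n\ge e^{g(n)}$ gives the rate $\exp(-\beta\sum_{k\le n}g(k)/k)$. In particular, polynomial growth gives $e^{-\beta(\log n)^2}$, and stretched exponential growth gives stretched exponential decay with the same exponent. Quadratic polynomials show that this is optimal, up to $\beta$, from polynomial growth upwards. For the quadratic Fibonacci map we also find the constant.
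\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

Throughout, $f:I\to I$ is a $C^1$ map of a compact interval. Its critical set $\Crit$ is finite and non-empty, and $f$ is $C^3$ outside $\Crit$. Near $c\in\Crit$ we assume that
\[
f(x)=f(c)\pm|h_c(x)|^{\ell_c},
\]
where $\ell_c>1$, $h_c$ is a $C^3$ local diffeomorphism with $h_c(c)=0$, and the sign may depend on the side of $c$. The orders need not be equal, and we put $\ell=\max\ell_c$. All periodic points are hyperbolic repelling, and $f$ is topologically exact: every non-degenerate interval has an iterate equal to $I$. Finally, we assume the \emph{large derivatives} condition
\begin{equation}\tag{LD}
D_n(c):=|(f^n)'(f(c))|\to\infty\quad\text{for each }c\in\Crit .
\end{equation}
Such a map has a unique absolutely continuous invariant probability measure $\mu$, whose density is in $L^p$ for all $p<\ell/(\ell-1)$ \cite{BRSS,RS}.

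Let $\mathcal B$ be either $BV$ or a H\"older space $C^\eta$ with $0<\eta\le1$, and put
\[
\Cor_n(\mathcal B)=\sup_{\|\varphi\|_\infty\le1,\ \|\psi\|_{\mathcal B}\le1}
\left|\int(\varphi\circ f^n)\psi\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\right| .
\]
We compare this with the speed of topological mixing,
\[
\theta_n=\sup\{|J| : J\subset I\text{ an interval},\ f^n(J)\ne I\}.
\]

\begin{theorem}[The rate of mixing]\label{exact}
The limit $\chi=\lim-\frac1n\log\theta_n$ exists, and for some $b>0$
\[
\Cor_n(BV)\ge b\,\theta_n,\qquad \Cor_n(C^\eta)\ge b\,\theta_n^{1+\eta}.
\]
\begin{description}
\item[Exponential case] If $\chi>0$, then $\Cor_n(\mathcal B)$ decays exponentially.
\item[Subexponential case] If $\chi=0$, then
\[
\Cor_n(BV)=\theta_n^{1+o(1)},\qquad \Cor_n(C^\eta)\le\theta_n^{1-o(1)} .
\]
If moreover $\log\theta_{2n}\sim\log\theta_n$, then $\Cor_n(C^\eta)=\theta_n^{1+o(1)}$ for each $\eta$.
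\end{description}
\end{theorem}

A rate that is valid for all bounded $\varphi$ and all H\"older $\psi$, with constants depending on $\varphi$ and $\psi$, is at least $b_\eta\theta_n^{1+\eta}$ for every $\eta$, by the uniform boundedness principle. So when $\chi=0$, the optimal rate for the H\"older class is also $\theta_n^{1+o(1)}$. Exponential mixing for H\"older observables is already well understood \cite{NS,PR,RS,RL}. The new content of the theorem is the subexponential case.

Next we express the rate through $D_n$. Call $g:\mathbb N\to(0,\infty)$ a \emph{gauge} if it is non-decreasing and unbounded and $g(n)/n$ is non-increasing. Put
\[
G(n)=\sum_{k=1}^n\frac{g(k)}k .
\]

\begin{theorem}[Growth of derivatives and decay]\label{growth}
Let $g$ be a gauge, and suppose that $D_n(c)\ge e^{g(n)}$ for all $c\in\Crit$ and all large $n$. Then there are $C,\beta>0$ such that
\[
\Cor_n(\mathcal B)\le Ce^{-\beta G(n)}\quad\text{for all }n\ge1 .
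\]
In particular:
\begin{description}
\item[Polynomial case] If $D_n(c)\ge bn^\tau$ for some $b,\tau>0$, then $\Cor_n(\mathcal B)\le Ce^{-\beta(\log n)^2}$.
\item[Stretched exponential case] If $D_n(c)\ge be^{\tau n^\alpha}$ for some $b,\tau>0$ and $\alpha\in(0,1)$, then $\Cor_n(\mathcal B)\le Ce^{-\beta n^\alpha}$.
\end{description}
\end{theorem}

Bruin, Luzzatto and van Strien \cite{BLS} gave the first bounds of this kind, for maps with equal critical orders; for unequal orders see \cite{Ce}. From $D_n\ge bn^\tau$ with $\tau>2\ell-1$ they obtained a polynomial rate. In the stretched exponential case they obtained every exponent $\tilde\alpha<\alpha$. Rivera-Letelier and Shen \cite{RS} then proved that (LD) alone gives a super-polynomial, but unspecified, rate. Every map satisfying (LD) admits a gauge, and $G(n)/\log n\to\infty$ for every gauge. So Theorem~\ref{growth} contains their rate, and improves it as soon as anything is known about $D_n$.

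\begin{theorem}[Sharpness]\label{sharp}
Let $g$ be a gauge with $g(n)=o(n)$ and $\liminf g(n)/\log n>0$. There is a real quadratic polynomial that satisfies, on its dynamical core, the hypotheses of Theorem~\ref{growth}, and for which there are $C,\beta>0$ with
\[
e^{-CG(n)}\le\Cor_n(\mathcal B)\le e^{-\beta G(n)}\quad\text{for all large }n .
\]
\end{theorem}

The quadratic Fibonacci map \cite{LM} was shown in \cite{BLS} to mix faster than any polynomial. We find its exact rate.

\begin{corollary}\label{fib}
For the quadratic Fibonacci map, and for $\mathcal B=BV$ or any $C^\eta$,
\[
\lim_{n\to\infty}\frac{\log\Cor_n(\mathcal B)}{(\log n)^2}
=-\frac{\log2}{6\log^2\frac{1+\sqrt5}2}.
\]
\end{corollary}

\subsection{Techniques and questions}

The main new estimate is that an orbit returning to its own scale near $\Crit$ after $s$ iterates gains a factor $e^{bg(s)}$, uniformly in the scale. We prove it by cutting the orbit into blocks that shadow critical orbits, in the spirit of Graczyk and Smirnov \cite{GS}. We then feed it into an induction on scales, which produces the sum $G$. That induction, and Lemmas~\ref{return} and~\ref{landing}, are adapted from Shen \cite{Sh}. All of this rests on the backward contraction theorem of \cite{BRSS}.

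For Theorem~\ref{exact} we induce to large scale, as in \cite{BLS}, and show that every positive power of the lengths of the pieces is summable. This is a forward version of the vanishing of the badness exponent in \cite{RS}, where tails are also bounded in terms of the shrinking of pull-backs. We use it to show that $-\log\theta_n$ is almost subadditive, so that the tail estimate passes to correlations with no loss in the exponent. The last step combines Young's coupling \cite{Y} with Wiener's lemma, as in the renewal approach of \cite{Sa,Go}. Testing correlations on slowly growing intervals is an idea from the exponential setting \cite{NS,RL}.

Two questions remain open. We do not know whether $\Cor_n(C^\eta)=\theta_n^{1+o(1)}$ holds for each \emph{fixed} $\eta$ without the condition $\log\theta_{2n}\sim\log\theta_n$. We also do not prove that Theorem~\ref{growth} is sharp for gauges slower than $\log n$.

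\subsection{Overview of the paper}

Section~\ref{small} bounds $\theta_n$ in terms of $D_n$. Section~\ref{large} constructs the partition into pieces that reach large scale. Section~\ref{full} turns these into full returns and proves Theorems~\ref{exact} and~\ref{growth}. The quadratic examples are treated in Section~\ref{quad}.

\section{Returns to small scales}\label{small}

The goal of this section is the following estimate.

\begin{proposition}\label{shrink}
Under the hypothesis of Theorem~\ref{growth}, $\theta_n\le Ce^{-\beta G(n)}$ for some $C,\beta>0$. Under {\rm(LD)} alone, $\theta_n$ decays faster than any power of $n$.
\end{proposition}

The second claim follows from the first. Indeed, let
\[
g(n)=n\min_{k\le n}\frac1k\max\Big\{1,\ \inf_{m\ge k}\min_c\log D_m(c)\Big\}.
\]
This is a gauge, and $D_n(c)\ge e^{g(n)}$ for large $n$.

\subsection{Definitions and notation}

We write $\lesssim$, $\gtrsim$ and $\asymp$ for inequalities up to factors that depend only on $f$. The positive constants $C$ and $b$ may change from line to line, and may also depend on parameters fixed earlier.

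By (LD), no critical point is ever mapped into $\Crit$. Since $f(I)=I$, it follows that $\Crit\cap\partial I=\emptyset$. As in the proof of \cite[Theorem I]{RS}, we extend $f$ to a larger interval, without new critical points or non-repelling periodic points, so that the boundary is mapped into the boundary. Pull-backs are taken for this extension.

Let $\sigma(x)=\dist(x,\Crit)$. For $x$ in a small fixed neighbourhood of $c\in\Crit$, put $d(x)=|f(x)-f(c)|$ and $\ell(x)=\ell_c$. Elsewhere let $d$ be a positive constant, chosen so that $d$ is continuous. Put $B(\delta)=\{d<\delta\}$. Near $\Crit$ we have $\sigma\asymp d^{1/\ell(x)}$ and $|f'|\asymp d/\sigma$, and everywhere $|f''/f'|\lesssim1/\sigma$. Orbits are written $x_j=f^j(x_0)$, and images of intervals are written $Y_j=f^j(Y)$.

We use three known results.
\begin{description}
\item[(BC) Backward contraction {\cite[Theorem 1]{BRSS}}] Let $r>1$. If $\delta$ is small enough, then for all $n\ge0$, every component of $f^{-n}(B(r\delta))$ within distance $\delta$ of $f(\Crit)$ has length less than $\delta$.
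\item[(K) One-sided Koebe principle {\cite[Proposition 1]{BRSS}}] Suppose that $f^n$ maps an interval $T\ni x$ diffeomorphically onto a sufficiently short interval, and that $\dist(f^n(x),\partial T_n)\ge\tau|T_n|$. Then $\sup_T|(f^n)'|\le C(\tau)|(f^n)'(x)|$. In particular, up to factors depending on $\tau$, we have $|(f^n)'(x)|\gtrsim|T_n|/|T|$ and $\dist(x,\partial T)\gtrsim|T_n|/|(f^n)'(x)|$.
\item[(M) Ma\~n\'e's theorem {\cite{Ma}}] For each $\delta>0$ there are $C,b>0$ such that $|(f^n)'(x_0)|\ge C^{-1}e^{bn}$ whenever $x_0,\dots,x_{n-1}\notin B(\delta)$.
\end{description}

Let $L=\sup|f'|$. Every compact interval $J\subset I$ is the image of an interval of length at least $|J|/L$, so
\begin{equation}\label{theta}
\theta_{n+1}\le\theta_n\le L\theta_{n+1}.
\end{equation}
For $\rho>0$, exactness gives $N(\rho)$ such that $f^{N(\rho)}(Y)=I$ whenever $|Y|\ge\rho$. Applying the definition of $\theta_{n+N(\rho)}$, we find for each $n$ an interval $J$ with
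\begin{equation}\label{slow}
|J|\ge\theta_n/C(\rho),\qquad|J_j|<\rho\quad\text{for }0\le j\le n .
\end{equation}

A \emph{$\delta$-return} of length $s\ge1$ is an orbit $x_0,\dots,x_s$ with $d(x_0),d(x_s)\le2\delta$ and $d(x_j)\ge\delta$ for $0<j<s$. Its \emph{gain} is
\[
E=|(f^{s-1})'(x_1)|\,\delta^{1-1/\ell(x_s)}.
\]

\subsection{Expansion estimates}

\begin{lemma}\label{return}
Let $r\ge8$, let $\delta$ be small depending on $r$, and consider a $\delta$-return. There is an interval $T\ni x_1$ with $|T|<2\delta$ that $f^{s-1}$ maps diffeomorphically onto a component of $B(r\delta)$, and $f^j(T)\cap B(\delta/2)=\emptyset$ for $0\le j<s-1$. Moreover $E\gtrsim r^{1/\ell}$. Hence gains tend to infinity uniformly as $\delta\to0$.
\end{lemma}

\begin{proof}
Let $T^j$ be the component of $f^{-(s-j)}(B(r\delta))$ containing $x_j$. If $T^j$ met $B(\delta/2)$ for some $0<j<s$, then (BC) would give $|T^{j+1}|<\delta/2$. This would force $d(x_j)<\delta$, which is false. So $T=T^1$ is mapped diffeomorphically, and $|T|<2\delta$ by (BC) again. Now (K) gives $|(f^{s-1})'(x_1)|\gtrsim(r\delta)^{1/\ell(x_s)}/\delta$.
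\end{proof}

\begin{lemma}\label{landing}
If $\delta$ is small, $d(x_j)\ge\delta$ for $0\le j<s$, and $d(x_s)\le2\delta$, then
\[
\sum_{j<s}\frac{|(f^j)'(x_0)|}{\sigma(x_j)}\lesssim\frac{|(f^s)'(x_0)|}{\delta^{1/\ell(x_s)}} .
\]
\end{lemma}

\begin{proof}
Let $A(\delta)$ be the best constant at scale $\delta$. By (M) it is bounded as long as $\delta$ is bounded away from $0$. Take an orbit as in the statement for the scale $\delta/2$. Let $j_1<\dots<j_q=s$ consist of $s$ and the earlier times at which $d(x_j)<\delta$. Put $M_i=|(f^{j_i})'(x_0)|\delta^{-1/\ell(x_{j_i})}$.

The ratio $M_{i+1}/M_i$ is comparable to the gain of a $\delta$-return, so it tends to infinity as $\delta\to0$. The terms of the sum between $j_{i-1}$ and $j_i$ (before $j_1$, if $i=1$) add up to at most $A(\delta)M_i$. The term of index $j_i<s$ is $\lesssim M_i$. Hence
\[
A(\delta/2)\le2^{-1/\ell}(1+o(1))(A(\delta)+C),
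\]
and $A$ is bounded.
\end{proof}

The next lemma is the only place where the growth rate of $D_n$ enters.

\begin{lemma}\label{blocks}
There are $\delta_1,b>0$ with the following property. For every $\delta$-return with $\delta\le\delta_1$, we can write $s=t_1+\dots+t_q$ and $\log E\ge b\sum_i\gamma_i$, where each $i$ is of one of two kinds:
\begin{enumerate}
\item $\gamma_i=\log D_{t_i}(c)\ge1$ for some $c\in\Crit$, and there is $y\ne c$ such that $f^{t_i}$ is monotone between $c$ and $y$, and $d(f^j(y))\ge\delta/2$ for $0<j<t_i$;
\item $\gamma_i=t_i$.
\end{enumerate}
Under the hypothesis of Theorem~\ref{growth}, it follows that $\log E\ge b\,g(s)$, with a smaller $b$.
\end{lemma}

\begin{proof}
The last claim holds because $\gamma_i\ge b\,g(t_i)$ for both kinds, and $g$ is subadditive. For the main claim we choose $R$ large, then $\Delta$ small, and then $\delta_1<\Delta/4$.

\emph{Step 1: a nearby orbit.} Take $T$ from Lemma~\ref{return} with $r=8$, and let $c$ be the critical point near $x_0$. Consider the part of $T$ beyond $x_1$, as seen from $f(c)$. (If $x_0=c$, use a side of $f(c)$ that is covered by a neighbourhood of $c$.) It is the diffeomorphic image of an interval in $B(4\delta)$, and $f^{s-1}$ maps it over a component of $\{2\delta<d<8\delta\}$.

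So there is an orbit $y_0,\dots,y_s$ with $y_1\in T$ and $0<d(y_0)\le4\delta=d(y_s)$, such that $f^s$ maps a neighbourhood of $y_0$ diffeomorphically onto an interval centred at $y_s$ of length $\asymp\sigma(y_s)$. By Lemma~\ref{return}, $d(y_j)\ge\delta/2$ for $0<j<s$.

\emph{Step 2: a potential.} Write $\sigma_k,d_k,\ell_k$ for the values of $\sigma,d,\ell$ at $y_k$. Call $k\in[0,s]$ a \emph{visit} if $d_k<\Delta$. For a visit $k\ge1$, let
\[
\bar r_k=\dist(y_k,\partial B(R\Delta))\asymp(R\Delta)^{1/\ell_k}.
\]
Since $R$ is large, $\bar r_k\ge\sigma_k$. Let $r_k\le\bar r_k$ be maximal such that $f^k$ maps an interval $U\ni y_0$ diffeomorphically onto $(y_k-r_k,y_k+r_k)$. Put $\kappa_k=\min\{1,r_k/\sigma_k\}$ and $\kappa_0=1$, and define
\[
m_k=|(f^k)'(y_0)|\frac{\sigma_0}{\sigma_k},\qquad P_k=m_k^\ell\,\frac{d_k}{d_0}\,\kappa_k^{1-\ell}.
\]
To each visit $k\ge1$ we assign an earlier visit $j$. With $t=k-j$, we estimate
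\[
\Gamma=|(f^{t-1})'(y_{j+1})|\,(\sigma_k+r_k)^{\ell_k-1}.
\]

Suppose first that $r_k<\bar r_k$. By maximality, some $U_j$ with $j<k$ has a critical point $c$ as an endpoint. By (BC), $|U_{j+1}|<\Delta$, so $j$ is a visit. The point $f^t(c)$ is an endpoint of $U_k$, so $|f'(f^t(c))|\lesssim(\sigma_k+r_k)^{\ell_k-1}$. By (K), $|(f^{t-1})'(y_{j+1})|\gtrsim D_{t-1}(c)$. Therefore $\Gamma\gtrsim D_t(c)$.

Suppose next that $r_k=\bar r_k$, and let $j$ be the last visit before $k$. Again $|U_{j+1}|<\Delta$ by (BC), so (K) gives $\Gamma\gtrsim\bar r_k^{\,\ell_k}/\Delta\asymp R$. Also $\Gamma\ge C^{-1}e^{bt}$ by (M), with constants depending on $\Delta$ and $R$.

In both cases, (K) shows that $U_j$ contains an interval centred at $y_j$ of radius $\gtrsim r_k/|(f^t)'(y_j)|$. This interval contains no critical point, so its radius is at most $\kappa_j\sigma_j$. With $m=m_k/m_j$, this says that $m\kappa_j\gtrsim r_k/\sigma_k$. Hence $m\kappa_j/\kappa_k\gtrsim(\sigma_k+r_k)/\sigma_k$. We also have $md_k/d_j\asymp|(f^{t-1})'(y_{j+1})|\sigma_k^{\ell_k-1}$. Since $\ell\ge\ell_k$, we conclude that
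\[
\frac{P_k}{P_j}=\frac{md_k}{d_j}\Big(\frac{m\kappa_j}{\kappa_k}\Big)^{\ell-1}\gtrsim\Gamma .
\]

\emph{Step 3: conclusion.} In the first case $f^t(c)\in\overline{B(R\Delta)}$, so $t$ and $D_t(c)$ are as large as we like when $\Delta$ is small. Hence $\log(P_k/P_j)\ge\frac12\log D_t(c)\ge1$, and we have a block of the first kind, with $y=y_j$. In the second case $P_k/P_j\ge\max\{e,C^{-1}e^{bt}\}$ because $R$ is large. Hence $\log(P_k/P_j)\ge bt$, with a smaller $b$.

Starting at $k=s$ and repeating, we arrive at $P_0=1$. So $\log P_s\ge b\sum\gamma_i$. On the other hand, $\kappa_s\asymp1$ and $d_0\le d_s$ by Step 1. Together with (K), this gives $P_s\lesssim(m_sd_s/d_0)^\ell\asymp E^\ell$. As $E$ is large when $\delta_1$ is small, $\log P_s\le(\ell+1)\log E$.
\end{proof}

We decrease $\delta_1$ when necessary. For $\delta\le\delta_1$, let $\lambda(\delta)$ be the minimum of $1$ and the infimum of $(\log E)/s$ over all $\delta'$-returns with $\delta\le\delta'\le\delta_1$. By (M) and Lemma~\ref{return}, $\lambda(\delta)>0$.

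\begin{lemma}\label{legendre}
Under the hypothesis of Theorem~\ref{growth}, there are $b,C>0$ such that
\[
n\lambda(\delta)+C\log(1/\delta)\ge b\,G(n)\quad\text{for all }n\ge1\text{ and }\delta\le\delta_1 .
\]
\end{lemma}

\begin{proof}
Let $\lambda_k=\lambda(2^{-k}\delta_1)$ for $k\ge1$. Take a $\delta$-return with $2^{-k-1}\delta_1\le\delta<2^{-k}\delta_1$, and cut it at its visits to $B(2\delta)$. We get $2\delta$-returns with lengths $s_i$ and gains $E_i$, and
\[
\log E\ge\sum_i(\log E_i-C_1),
\]
where $C_1$ depends only on $f$. We may assume that $\log E_i\ge2C_1$.

Fix $n$. If $s_i\le n$, then Lemma~\ref{blocks} gives $\log E_i-C_1\ge b\,g(s_i)\ge bs_i\,g(n)/n$. If $s_i>n$, then $\log E_i-C_1\ge s_i(\lambda_k-C_1/n)$. So for every $n$,
\begin{equation}\label{rec}
\lambda_{k+1}\ge\min\{b\,g(n)/n,\ \lambda_k-C_1/n\}.
\end{equation}
Decrease $b$ so that $\lambda_1\ge b\,g(1)$. We claim that $n\lambda_k+C_1k\ge bG(n)$ for all $k\ge1$ and $n\ge0$. This is clear for $k=1$ and for $n=0$. If the minimum in \eqref{rec} is the first term, the claim for $(k+1,n)$ follows from the claim for $(k+1,n-1)$. Otherwise it follows from the claim for $(k,n)$.
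\end{proof}

\subsection{Growth of intervals}

For an interval $Y$ near $c\in\Crit$, put
\[
d(Y)=\sup_Yd,\qquad r(Y)=\frac{|f(Y)|}{d(Y)}\le2,\qquad\|Y\|=|f(Y)|\,d(Y)^{1/\ell-1}.
\]
Since $|f(Y)|\asymp|Y|d(Y)^{1-1/\ell_c}$, we have
\begin{equation}\label{norm}
\|Y\|\asymp|Y|\,d(Y)^{1/\ell-1/\ell_c}\gtrsim|Y|,\qquad
\|Y\|^\ell=|f(Y)|\,r(Y)^{\ell-1}\lesssim d(Y).
\end{equation}

\begin{lemma}\label{interval}
Given $K>1$, the following holds if $\delta_0$ is small. Let $Y\subset B(2\delta_0)$ be an interval and $\delta=d(Y)/2$. Suppose that $k\ge1$, that $Y_j\cap B(\delta)=\emptyset$ for $0<j<k$, and that $Y_k\subset B(2\delta_0)$. Put $\Lambda=\max\{K,e^{\lambda(\delta)k/4\ell}\}$.
\begin{enumerate}
\item[(a)] If $d(Y_k)\ge\delta$, then $|f(Y_k)|\ge\Lambda|f(Y)|$.
\item[(b)] If $Y_k$ meets $B(\delta)$, then $\|Y_k\|\ge\Lambda\|Y\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta'=\max\{\delta,d(Y_k)\}$, let $c$ be the critical point near $Y_k$, and take $x_0\in Y$. Cut the orbit at a time in $(0,k)$ where $d(x_j)$ is least, provided that this least value is below $\delta'$. Repeat with the part after the cut. Each piece that ends at a cut $j$ is a $d(x_j)$-return, and the last piece is a $\delta'$-return. All these scales lie in $[\delta,2\delta_0]$.

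Each cut costs a bounded factor, and the gains $E_i$ of the pieces are large. Hence
\[
|(f^{k-1})'(x_1)|\,\delta'^{\,1-1/\ell_c}\ge\prod E_i^{1/2}\ge\Gamma:=\max\{K_0,e^{\lambda(\delta)k/2}\},
\]
where $K_0\to\infty$ as $\delta_0\to0$. Since $f^{k-1}$ is injective on $Y_1$, we get $|Y_k|\ge\Gamma|f(Y)|\delta'^{\,1/\ell_c-1}$.

In case (a), $\delta'=d(Y_k)$, so $|f(Y_k)|\gtrsim\Gamma|f(Y)|$. In case (b), suppose first that $d(Y_k)\le2\delta$. Then $\delta'\le d(Y)$, and \eqref{norm} gives $\|Y_k\|\gtrsim\Gamma|f(Y)|\delta'^{\,1/\ell-1}\ge\Gamma\|Y\|$. If instead $d(Y_k)>2\delta$, then $r(Y_k)\ge\frac12$, and so
\[
\|Y_k\|^\ell\gtrsim|f(Y_k)|\gtrsim\Gamma|f(Y)|\gtrsim\Gamma\|Y\|^\ell .
\]
For large $K_0$, all these factors exceed $\Gamma^{1/2\ell}\ge\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{shrink}]
By Lemma~\ref{legendre}, it is enough to find $C$ such that
\begin{equation}\label{time}
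n\lambda(\delta)\le C\log(1/\delta)\quad\text{for }\delta=\theta_n^\ell/C .
\end{equation}
Fix $\delta_0$ as in Lemma~\ref{interval} with $K=2$. Take $\rho$ so small that an interval of length less than $\rho$ which meets $B(\delta_0)$ lies in $B(2\delta_0)$. Take $J$ as in \eqref{slow}. If no $J_j$ with $j\le n$ meets $B(\delta_0)$, then \eqref{time} follows from (M). Otherwise let $n_0$ be the first time that one does. By (M) and \eqref{norm}, $n_0\le C\log(1/\delta)$ and $\|J_{n_0}\|\ge\theta_n/C$.

Let $n_{i+1}\le n$ be the first time after $n_i$ at which $J_{n_{i+1}}$ meets $B(d(J_{n_i})/2)$. Let $n_p$ be the last of these times. By Lemma~\ref{interval}(b), the numbers $\|J_{n_i}\|$ increase. So, by \eqref{norm}, both $d(J_{n_i})/2$ and $|f(J_{n_i})|$ are at least $\delta$, if the constant in \eqref{time} is large. The same lemma now gives
\[
\|J_{n_p}\|\ge e^{\lambda(\delta)(n_p-n_0)/4\ell}\|J_{n_0}\|,
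\]
so $\lambda(\delta)(n_p-n_0)\le C\log(1/\delta)$.

Let $n'\le n$ be the last time at which $J_{n'}$ meets $B(\delta_0)$. If $n'>n_p$, Lemma~\ref{interval}(a) gives $|f(J_{n'})|\ge e^{\lambda(\delta)(n'-n_p)/4\ell}\delta$. This bounds $\lambda(\delta)(n'-n_p)$ in the same way. Finally $n-n'\le C\log(1/\delta)$ by (M). Adding these estimates gives \eqref{time}.
\end{proof}

\section{Inducing to large scales}\label{large}

For an interval $Z$, put
\[
\NL(Z,n)=\sum_{j<n}\int_{Z_j}\frac{dx}{\sigma(x)} .
\]
Suppose that $\NL(Z,n)\le A$. Then $f^n|Z$ is a diffeomorphism, each $f^{n-j}|Z_j$ has distortion at most $C(A)$, and $\sigma$ varies by a factor at most $e^A$ on each $Z_j$ with $j<n$. Consequently
\begin{equation}\label{sub}
\NL(Z',n)\le C(A)\,|Z'|/|Z|\quad\text{for every interval }Z'\subset Z .
\end{equation}
In particular, $\log|(f^n)'|\circ(f^n|Z)^{-1}$ is Lipschitz with constant $C(A)/|Z_n|$.

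\begin{proposition}\label{induce}
For each $\epsilon\in(0,1)$ there are $C>0$ and $\rho\in(0,|I|)$ with the following property. Every interval $J\subset I$ with $|J|<\rho$ has a countable partition (mod $0$) into intervals $Z$, with times $\tau=\tau(Z)\ge1$, such that
\begin{enumerate}
\item $|Z_j|<\rho$ for $j<\tau$, and $|Z_\tau|\ge\rho$;
\item $\NL(Z,\tau)\le C$;
\item $\sum_Z|Z|^\epsilon\le C$.
\end{enumerate}
\end{proposition}

By (1) and \eqref{theta} we have $|Z|\le L\theta_\tau$. So (3) yields the tail estimate
\begin{equation}\label{tail}
\sum_Z|Z|\,\theta_{\tau(Z)}^{-(1-\epsilon)}\le C .
\end{equation}

\subsection{Distortion during one step}

Call an interval $Y\subset B(2\delta_0)$ \emph{short} if $r(Y)\le\frac12$. In that case $\inf_Yd\ge d(Y)/2$ and $\int_Ydx/\sigma\asymp r(Y)$. We always take $\rho$ so small that an interval of length less than $\rho$ which meets $B(\delta_0)$ lies in $B(2\delta_0)$.

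\begin{lemma}\label{step}
There is $A$, depending only on $f$, with the following property. Let $H>1$, take $\delta_0$ small, and then take $\rho$ small. For a short interval $Y$ with $|Y|<\rho$, let $k\ge1$ be the first time at which either
\begin{itemize}
\item $|Y_k|\ge\rho$, or
\item $Y_k$ meets $B(\delta_0)$ and $\|Y_k\|\ge H\|Y\|$.
\end{itemize}
Then $\NL(Y,k)\le A$.
\end{lemma}

\begin{proof}
The time $k$ is finite by exactness. We use Lemma~\ref{interval} with $K=2^{\ell-1}H^\ell$. By part (b), $Y_j$ avoids $B(d(Y)/2)$ for $0<j<k$.

Let $p$ be the last time in $(0,k)$ at which $Y_p$ meets $B(\delta_0)$, with $p=0$ if there is none. Put $i_0=0$. While $i_{q-1}<p$, choose $i_q\in(i_{q-1},p]$ minimising $\inf_{Y_{i_q}}d$. Then $Y_{i_q}$ meets $B(\delta_0)$, so $\|Y_{i_q}\|<H\|Y\|$.

We show by induction that
\[
|f(Y_{i_q})|\ge K^q|f(Y)|\quad\text{and}\quad r(Y_{i_q})\le2^{-q}r(Y).
\]
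By the inductive hypothesis $Y_{i_{q-1}}$ is short. By the choice of $i_{q-1}$, or by the first paragraph if $q=1$, the intervals $Y_j$ with $i_{q-1}<j\le p$ avoid $B(d(Y_{i_{q-1}})/2)$. So Lemma~\ref{interval}(a) gives the first inequality. By \eqref{norm}, it implies that $r(Y_{i_q})^{\ell-1}\le H^\ell K^{-q}r(Y)^{\ell-1}$, which gives the second.

Apply Lemma~\ref{landing}, with $\delta=\inf_{Y_{i_q}}d$, to the orbits from time $i_{q-1}+1$ to time $i_q$. Integrating, we get
\[
\sum_{i_{q-1}<j\le i_q}\int_{Y_j}\frac{dx}\sigma\lesssim r(Y_{i_q})\le2^{-q}.
\]
The term $j=0$ is $\lesssim1$. For $p<j<k$, the intervals $Y_j$ avoid $B(\delta_0)$ and have length less than $\rho$. By (M), they contribute at most $C(\delta_0)\rho\le1$.
\end{proof}

\subsection{Construction of the partition}

\begin{proof}[Proof of Proposition~\ref{induce}]
Fix an integer $M\ge2C(A)$, where $C(A)$ bounds the distortion in Lemma~\ref{step}. To \emph{chop} an interval $X\subset B(2\delta_0)$ means to cut it into $M$ equal parts, and also at $\Crit$ and wherever $d$ is a power of $\frac23$. The resulting pieces $Y'$ are short, and $\|Y'\|/\|X\|\gtrsim|Y'|/|X|$ by \eqref{norm}. Either their number is bounded, or $|X|\asymp d(X)^{1/\ell_c}$ and their lengths are dominated by a geometric sequence towards $c$. In both cases
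\begin{equation}\label{chop}
\sum_{Y'}\Big(\frac{|Y'|}{|X|}\Big)^{\epsilon}\Big(\frac{\|X\|}{\|Y'\|}\Big)^{\epsilon/2}
\lesssim\sum_{Y'}\Big(\frac{|Y'|}{|X|}\Big)^{\epsilon/2}\le C_\epsilon ,
\end{equation}
where $C_\epsilon$ does not depend on $H$, $\delta_0$ or $\rho$.

Iterate $J$ until the first time $n_0\ge0$ at which $J_{n_0}$ has length at least $\rho$ or meets $B(\delta_0)$. By (M), $\NL(J,n_0)\le1$ if $\rho$ is small, and $|J_{n_0}|\ge|J|/C(\delta_0)$. If $|J_{n_0}|\ge\rho$, we are done. Otherwise chop $J_{n_0}$ and pull the pieces back to $J$. They form the first generation.

In general, a piece $Z$ comes with a time $n$ for which $Y=Z_n$ is short. Take $k$ from Lemma~\ref{step}. If $|Y_k|\ge\rho$, put $Z$ in the partition, with $\tau(Z)=n+k$. Otherwise chop $Y_k$ and pull the pieces back to $Z$. These are the children of $Z$, and their time is $n+k$. Property (1) is clear.

By the choice of $M$, a descendant of $Z$ that is $i$ generations younger occupies, at time $n$, at most a proportion $2^{-i}$ of $Y$. Summing \eqref{sub} over the ancestors of a piece, we find that $\NL(Z,n+k)$ is bounded by a constant depending only on $f$. This proves (2).

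Put $V(Z)=|Z|^\epsilon\|Z_n\|^{-\epsilon/2}$. By bounded distortion, \eqref{chop} and $\|Y_k\|\ge H\|Y\|$, the children $Z'$ of $Z$ satisfy
\[
\sum_{Z'}V(Z')\le C'_\epsilon H^{-\epsilon/2}V(Z).
\]
Choose $H$ so that this factor is at most $\frac12$. The sum of $V$ over the first generation is at most $C|J|^\epsilon\|J_{n_0}\|^{-\epsilon/2}\le C$. Since $|Z|^\epsilon\lesssim V(Z)$, the sum of $|Z|^\epsilon$ over generation $i$ is at most $C2^{-i}$. This proves (3). It also shows that almost every point of $J$ belongs to an element of the partition.
\end{proof}

\subsection{Subadditivity}

Write $\Theta(n)=\log(|I|/\theta_n)$.

\begin{lemma}\label{subadd}
For each $\epsilon\in(0,1)$ there is a non-decreasing subadditive function $\Psi$ with
\[
\Theta\le\Psi\le(1-\epsilon)^{-1}\Theta+C .
\]
In particular, $\chi=\lim\Theta(n)/n$ exists.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{induce} to the interval $J$ of \eqref{slow}. Then $\tau(Z)>n$ for all $Z$, and $|J|=\sum|Z|\le C\max|Z|^{1-\epsilon}$. Choose $Z$ with $|Z|^{1-\epsilon}\ge\theta_n/C$.

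Let $X$ be a compact interval with $f^m(X)\ne I$, and let $N=N(\rho)$. A subinterval of $Z_\tau$, of length at least $L^{-N}|X|$, is mapped onto $X$ by $f^N$. Its preimage in $Z$ has length at least $|Z||X|/C$, and $f^{n+m}$ does not map that preimage onto $I$. Therefore
\[
\Theta(m+n)\le\Theta(m)+(1-\epsilon)^{-1}\Theta(n)+C .
\]
Let $\Psi(n)$ be the minimum of $\sum_i\big((1-\epsilon)^{-1}\Theta(n_i)+C\big)$ over all ways of writing $n=\sum n_i$ with $n_i\ge1$. This function has the stated properties. Since $\Psi(n)/n$ converges and $\epsilon$ is arbitrary, $\Theta(n)/n$ converges too.
\end{proof}

\section{Full returns}\label{full}

Fix $\eta\in(0,1]$ and a small $\epsilon>0$, and take $\Psi$ from Lemma~\ref{subadd}. Put $w_0=e^{(1-3\epsilon)\Psi}$. For a small $\kappa>0$, to be chosen below, define $w(0)=1$ and
\[
w(n)=\min_{n=\sum n_i}\ \prod_i\min\{w_0(n_i),e^{\kappa n_i}\}.
\]
The weight $w$ is non-decreasing and submultiplicative, and
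\begin{equation}\label{wup}
w(n)\le\min\{e^{\kappa n},\ C\theta_n^{-(1-2\epsilon)}\},
\end{equation}
with $C$ independent of $\kappa$. Grouping the factors of each type gives $w(n)\ge\min_{m\le n}e^{\kappa m}w_0(n-m)$, where $w_0(0)=1$. If $\chi>0$, then $w$ grows exponentially. If $\chi=0$, then $e^{\kappa m}\ge w_0(m)/C$, and so
\begin{equation}\label{wlow}
w(n)\ge C^{-1}\theta_n^{-(1-3\epsilon)}.
\end{equation}
In both cases $w$ grows faster than any power of $n$, by Proposition~\ref{shrink}.

Given a constant $A$, call a measure \emph{standard} if it has the form $h\,dx$ on an interval of length at least $1/A$, with $|\log h(x)-\log h(y)|\le A|x-y|^\eta$. We write $|\nu|$ for the total variation of $\nu$.

\begin{proposition}\label{regen}
There are constants $A,C,\kappa$ and an interval $\Omega$, whose normalised Lebesgue measure $m$ is standard, with the following property. Every standard measure $\nu$ is a countable sum of positive measures $\nu_i$, with times $t_i\ge1$, such that
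\begin{enumerate}
\item $\nu_i$ is carried by an interval that $f^{t_i}$ maps diffeomorphically onto $\Omega$, and $f^{t_i}_*\nu_i=|\nu_i|m$;
\item the corresponding inverse branches of $f^{t_i-j}$ on $\Omega$, for $0\le j<t_i$, are $C$-Lipschitz;
\item $\sum|\nu_i|w(t_i)\le C|\nu|$;
\item two of the times $t_i$ differ by $1$.
\end{enumerate}
Moreover, $f^\tau_*(dx|Z)$ is standard for each piece $Z$ in Proposition~\ref{induce}.
\end{proposition}

\subsection{From large scale to full return}

\begin{proof}[Proof of Proposition~\ref{regen}]
Take $\rho$ from Proposition~\ref{induce}, and put $N=N(\rho/3)$. Let $\Omega$ be a compact interval disjoint from $f^j(\Crit\cup\partial I)$ for $0\le j\le N+1$. For $n\in\{N,N+1\}$, finitely many intervals are mapped diffeomorphically onto $\Omega$ by $f^n$. Every interval of length at least $\rho/3$ contains one of them.

We describe one round of the construction. Cut the support of $\nu$ into $M$ equal intervals of length less than $\rho$, and apply Proposition~\ref{induce} to each. By \eqref{sub}, the logarithm of the density of $f^\tau_*(\nu|Z)$ has H\"older constant at most $A(C/M)^\eta+C$. If $M$ is large in terms of $A$, this is at most a constant $A_0$ independent of $A$.

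Write $f^\tau_*(\nu|Z)$ as a sum of two equal measures. For one of them take $n=N$, and for the other take $n=N+1$. In each case choose an interval in the middle third of $Z_\tau$ that $f^n$ maps diffeomorphically onto $\Omega$. The two parts of the measure outside this interval end the round at time $\tau$. The part inside is pushed to $\Omega$ at time $\tau+n$. There it has a density $h$ whose logarithm has H\"older constant at most some $A_1$ independent of $A$.

We declare that the constant part $\frac12\min h$ has \emph{returned}. The logarithm of the remaining density has H\"older constant at most $2A_1$. With $A=\max\{1,A_0,2A_1,3/\rho,1/|\Omega|\}$, all the parts that have not returned are standard. A fixed proportion $\xi>0$ of the mass has returned.

Let $a_i$ and $\tau_i$ be the masses and times of all the parts produced in one round. By \eqref{tail} and \eqref{theta}, $\sum a_i\theta_{\tau_i}^{-(1-\epsilon)}\le C|\nu|$. By \eqref{wup}, the parts with $\tau_i>n_0$ contribute at most $C\theta_{n_0}^\epsilon|\nu|$ to $\sum a_iw(\tau_i)$. For the other parts, $w(\tau_i)\le e^{\kappa n_0}$. Taking $n_0$ large and then $\kappa$ small, we get
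\[
\sum a_i(w(\tau_i)-1)\le\tfrac12\xi|\nu|\quad\text{for every standard }\nu .
\]
Thus the weighted mass that has not returned is at most $(1-\xi/2)|\nu|$, and the weighted mass that has returned is at most $2|\nu|$.

Repeat the round on the parts that have not returned, and pull everything back to the support of $\nu$. Since $w$ is submultiplicative, (3) holds with $C=4/\xi$. Properties (1) and (4) hold by construction. For large $M$, the inverse branch of a complete round is a contraction. The inverse branch of a final portion of a round is uniformly Lipschitz, by bounded distortion. This gives (2).
\end{proof}

\subsection{Renewal estimates}

Put $W=w^{1-\epsilon}$ and $\varepsilon_n=(n+1)/W(n)$. Apply Proposition~\ref{regen} to $m$ itself, writing $m=\sum m_i$ with times $t_i$. Define
\[
p_t=\sum_{t_i=t}|m_i|,\qquad\zeta_j=f^j_*\sum_{t_i>j}m_i,\qquad q_j=|\zeta_j|=\sum_{t>j}p_t .
\]
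Then $q_j\le C/w(j)$, so $\sum q_jW(j)<\infty$. Let $p(z)$ and $q(z)=(1-p(z))/(1-z)$ be the generating functions, and define $u_k$ by $\sum u_kz^k=1/(1-p(z))$. Since $f^n_*m=\zeta_n+\sum_{t\le n}p_tf^{n-t}_*m$, we have
\begin{equation}\label{renewal}
f^n_*m=\sum_{k=0}^nu_k\zeta_{n-k}.
\end{equation}

We use Wiener's lemma with weights \cite{GRS}. It states that if $W$ is submultiplicative, $\sum|q_j|W(j)<\infty$, and $q$ has no zero in the disc $|z|\le\lim W(n)^{1/n}$, then the coefficients of $1/q$ are also summable against $W$.

By Proposition~\ref{regen}(4), $q$ has no zero in the closed unit disc. If $\chi=0$, this is the disc in question. If $\chi>0$, then $q$ is analytic and has no zero on a slightly larger disc, and it suffices to decrease $\kappa$; this does not change the decomposition. Now $1/q(z)=(1-z)\sum u_kz^k$. So with $\bar u=1/q(1)$ we obtain $|u_k-\bar u|\le C/W(k)$. By \eqref{renewal} and submultiplicativity,
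\[
\Big|f^n_*m-\bar u\sum_{j\ge0}\zeta_j\Big|\le C\varepsilon_n .
\]
Hence $\bar u\sum\zeta_j$ is an absolutely continuous invariant probability measure, and so it equals $\mu$. In particular $\mu\ge\bar um$. An iterate of $f$ maps $\Omega$ onto $I$, so the density of $\mu$ is bounded away from zero.

\subsection{Proof of Theorems \ref{exact} and \ref{growth}}

\emph{Upper bounds.} For a signed measure $\nu$, put $e_n(\nu)=|f^n_*\nu-\nu(I)\mu|$. Suppose that $\nu=\sum\nu_i$, where $|\nu_i|\le a_i$ and $e_n(f^{\tau_i}_*\nu_i)\le a_i\varepsilon_n$ for all $n\ge0$. Treating the cases $\tau_i\le n$ and $\tau_i>n$ separately, and using submultiplicativity, we get
\begin{equation}\label{transfer}
e_n(\nu)\le2\varepsilon_n\sum a_iW(\tau_i).
\end{equation}
We apply this three times.

First, $e_n(m)\le C\varepsilon_n$, so Proposition~\ref{regen} gives $e_n(\nu)\le C|\nu|\varepsilon_n$ for every standard $\nu$. A H\"older function is the difference of two standard densities of comparable norm. Hence
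\begin{equation}\label{base}
e_n(\psi m)\le C\|\psi\|_{\mathcal B}\,\varepsilon_n
\end{equation}
for $\mathcal B=C^\eta$.

Second, Proposition~\ref{induce} and \eqref{tail} give $e_n(dx|J)\le C\varepsilon_n$, uniformly over all intervals $J$. A monotone function is a superposition of indicators of intervals, so \eqref{base} also holds for $\mathcal B=BV$.

Third, write
\[
\psi\mu=\bar u\sum_i\sum_{j<t_i}\psi\,f^j_*m_i .
\]
The image of $\psi f^j_*m_i$ under $f^{t_i-j}$ is $|m_i|(\psi\circ v_{ij})m$, where $v_{ij}$ is a monotone $C$-Lipschitz inverse branch. Thus $\|\psi\circ v_{ij}\|_{\mathcal B}\le C\|\psi\|_{\mathcal B}$. Also $\sum|m_i|t_iW(t_i)<\infty$. By \eqref{transfer} and \eqref{base}, $e_n(\psi\mu)\le C\|\psi\|_{\mathcal B}\varepsilon_n$. That is,
\[
\Cor_n(\mathcal B)\le C\varepsilon_n .
\]
If $\chi>0$, this bound is exponential. If $\chi=0$, then \eqref{wlow} and Proposition~\ref{shrink} show that it is at most $\theta_n^{1-5\epsilon}$ for large $n$. Since $\epsilon$ is arbitrary, the upper bounds in Theorem~\ref{exact} follow. Theorem~\ref{growth} follows from them, Proposition~\ref{shrink} and the inequality $G(n)\le g(1)n$.

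\emph{Lower bounds.} Choose $\rho$ so that intervals of length less than $\rho$ have $\mu$-measure at most $\frac12$. If $|J_n|<\rho$, $\varphi=1_{J_n}$, and $\psi\ge0$ vanishes outside $J$, then the correlation is
\[
(1-\mu(J_n))\int\psi\,d\mu\ge\frac12\int\psi\,d\mu .
\]
Take $J$ as in \eqref{slow}, and take $\psi=1_J$ or $\psi=\dist(\cdot,I\setminus J)^\eta$. Since the density of $\mu$ is bounded below, we get the two general lower bounds.

Finally, suppose that $\log\theta_{2n}\sim\log\theta_n$. Take $J$ as in \eqref{slow} for the time $2n$, so that $\mu(J)\ge\theta_n^{1+o(1)}$. The previous argument, applied to $J_n$, gives
\[
\mu(J_n)\le C\Cor_n(BV)\le\theta_n^{1-o(1)}.
\]
Let $\psi$ take values in $[0,1]$, equal $1$ on $J$, vanish outside the $\theta_n^\epsilon$-neighbourhood of $J$, and satisfy $\|\psi\|_{C^\eta}\le C\theta_n^{-\epsilon}$. The $L^p$ bound on the density gives $\int\psi\,d\mu\le C\theta_n^{\epsilon/2\ell}$. So the correlation of $\varphi=1_{J_n}$ and $\psi$ is at least
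\[
\mu(J)-\mu(J_n)\int\psi\,d\mu\ge\theta_n^{1+o(1)}.
\]
Hence $\Cor_n(C^\eta)\ge\theta_n^{1+\epsilon+o(1)}$ for every $\epsilon>0$. \qed

\section{Quadratic examples}\label{quad}

\subsection{Combinatorial structure}

Let $f(x)=1-ax^2$ on $I=[1-a,1]$, and write $c_n=f^n(0)$. We recall some kneading theory; see \cite{HK,BB}. For a cutting time $S$, let $S^-$ be the preceding cutting time, and let $z(S)>0$ be the closest precritical point of order $S$. Then $f^S$ is monotone on $(0,z(S^-))$ and vanishes at $z(S)$. The gap between $S$ and the next cutting time is itself a cutting time $S'$, and
\[
z(S')<|c_S|<z(S'^-).
\]

Given positive integers $M_k$, put $s_0=1$, $s_1=2$ and
\[
s_{k+1}=s_k+M_ks_{k-1}.
\]
We prescribe the cutting times $1$, $2$ and $s_k+js_{k-1}$ for $1\le j\le M_k$. The associated kneading map $Q$ is non-decreasing and unbounded, with $Q(i)\le i-2$ for $i\ge2$. It is therefore realised by a non-renormalizable quadratic map. This map is exact on $I$ and has only repelling periodic points. The Fibonacci map corresponds to $M_k\equiv1$. We always take $M_k=1$ for $k<k_0$, where $k_0$ is large.

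Write
\[
F_k=f^{s_k},\quad z_k=z(s_k),\quad z_k'=z(s_k^-),\quad y_{k,j}=c_{s_k+js_{k-1}},\quad v_k=|c_{s_k}|.
\]
For $0\le j<M_k$ we have $z_{k-1}<|y_{k,j}|<z'_{k-1}$. On this range $|F_{k-1}|$ is increasing, and $v_{k+1}<z_k'\le z_{k-1}$. Hence
\[
v_k=|y_{k,0}|>|y_{k,1}|>\dots>|y_{k,M_k}|=v_{k+1}.
\]
We need the following extension property.
\begin{description}
\item[(E)] Let $S=s_k+js_{k-1}$ with $k\ge3$ and $1\le j\le M_k$. Then $f^{S-1}$ maps a neighbourhood of $1$ in $\mathbb R$, containing $f([0,z(S^-)))$, diffeomorphically onto the interval between $c_{s_{k-1}}$ and $c_{s_{k-3}}$. This interval contains $(-v_{k-1},v_{k-1})$.
\end{description}
To prove (E), note that $f^{S-1}=F_{k-1}\circ f^{S^--1}$, and that $F_{k-1}$ maps each of $\pm(0,z'_{k-1})$ onto the stated interval. By induction, the image of the branch of $f^{S^--1}$ contains $(-z'_{k-1},z'_{k-1})$, because $z'_{k-1}\le z_{k-2}<v_{k-1}$. The induction starts from the branch of $f^4$ at $1$, whose image is $(c_2,c_1)$.

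\subsection{Metric estimates}

Put $e_k=\log(v_k/v_{k+1})$. For the Fibonacci map, Lyubich and Milnor \cite[Theorem 1.3]{LM} proved that
\begin{equation}\label{LM}
e_k=\tfrac k3\log2+O(1).
\end{equation}
The next lemma extends their recursion for these scaling factors.

\begin{lemma}\label{geom}
If $k_0$ is large, then for all $k\ge k_0-1$ we have $e_k\ge2$ and
\begin{equation}\label{erec}
2e_{k+1}=e_k+M_k(e_{k-1}+\xi_k),\qquad\tfrac12\le\xi_k\le1 .
\end{equation}
Moreover, if $k\ge k_0$, $S=s_k+js_{k-1}$ with $0\le j<M_k$, and $S\le n<S+s_{k-1}$, then
\begin{equation}\label{Dtheta}
\log D_n\ge2e_k+je_{k-1}-C,\qquad
\log\frac1{\theta_S}\le\sum_{i\le k}e_i+je_{k-1}+C .
\end{equation}
\end{lemma}

\begin{proof}
Let $P_k=D_{s_k-1}$ and $\epsilon_k=e^{-e_{k-1}}+e^{-e_k}$. Suppose that $e_{k-1}$ is large, and let $y=y_{k+1,j}$ with $j<M_{k+1}$. The map $F_k$ sends the interval between $0$ and $y$ onto a subinterval of $[-v_k,v_k]$ of length $v_k+|y_{k+1,j+1}|$. By (E) and the Koebe principle for negative Schwarzian derivative, each $f^m$ with $m<s_k$ has distortion $1+O(e^{-e_{k-1}})$ on $[f(y),1]$. Hence $aP_ky^2=v_k(1+O(\epsilon_k))$. Up to factors $1+O(\epsilon_k)$, it follows that
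\begin{equation}\label{scal}
|y|=v_{k+1},\qquad aP_k=v_k/v_{k+1}^2,\qquad|F_k'(y)|=2e^{e_k}.
\end{equation}
The chain rule gives $P_{k+1}/P_k=\prod_{j<M_k}|F'_{k-1}(y_{k,j})|$. Substituting \eqref{scal}, we obtain
\[
2e_{k+1}-e_k=M_k\big(e_{k-1}+\log2+O(\epsilon_{k-1})\big)+O(\epsilon_k+\epsilon_{k+1}).
\]

Suppose that $e_{k-2},e_{k-1},e_k$ exceed a large constant $e_*$. The last error term is bounded, so $e_{k+1}\ge e_*-O(1)$. Then all the error terms are small, \eqref{erec} holds, and $e_{k+1}>e_*$. By \eqref{LM}, the Fibonacci map has three consecutive terms greater than $e_*$. The Fibonacci parameter is unique \cite[Theorem 1.1]{LM}, so our parameters converge to it as $k_0\to\infty$. The same three terms therefore exceed $e_*$ when $k_0$ is large, and the induction starts.

Write $n=S+m$. Then
\[
D_n=P_k\cdot\prod_{i<j}|F'_{k-1}(y_{k,i})|\cdot2a|y_{k,j}|\cdot|(f^m)'(f(y_{k,j}))|
\ge e^{2e_k+je_{k-1}}D_m ,
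\]
by \eqref{scal} and the distortion bound. By induction $\inf_mD_m>0$, and the first inequality in \eqref{Dtheta} follows.

Finally, $f^S$ maps $[0,z(S)]$ onto the interval between $y_{k,j}$ and $0$, so $\theta_S\ge z(S)$. By (E) and the Koebe principle, $D_{S-1}z(S)^2\asymp v_k$. Also $D_{S-1}\le P_k(3e^{e_{k-1}})^j$. Thus $z(S)\gtrsim v_{k+1}e^{-je_{k-1}}$, which is the second inequality.
\end{proof}

\subsection{Proof of Theorem \ref{sharp} and Corollary \ref{fib}}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Put $\hat e_{k_0-1}=\hat e_{k_0}=1$. For $k\ge k_0$, let $M_k$ be the least positive integer for which
\[
\hat e_{k+1}:=\tfrac12\big(\hat e_k+M_k(\hat e_{k-1}+\tfrac12)\big)\ge g(s_k+M_ks_{k-1}).
\]
Such an integer exists because $g(n)=o(n)$. Comparison with \eqref{erec} gives $\hat e_k\le e_k\le C\hat e_k$. For large $k$, and $n$ as in Lemma~\ref{geom}, subadditivity of $g$ gives
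\[
\log D_n\ge2g(s_k)+j\,g(s_{k-1})-C\ge g(n)-C .
\]
Running the construction with $2g$ in place of $g$ removes the constant $C$. Theorem~\ref{growth} then gives the upper bound.

For the lower bound, the minimality of $M_k$ gives
\[
\hat e_k+j(\hat e_{k-1}+\tfrac12)<2g(s_k+js_{k-1})\quad\text{for }1\le j<M_k .
\]
So $\hat e_{k+1}\le2g(s_{k+1})$ if $M_k\ge2$, while $\hat e_{k+1}\le\max\{\hat e_k,\hat e_{k-1}\}+1$ if $M_k=1$. Since $s_k\ge2s_{k-2}$ and $g(n)\ge b\log n$, it follows that
\[
\hat e_k\le2g(s_k)+k\le Cg(s_k)\le C\big(G(s_k)-G(s_{k-2})\big).
\]
Now \eqref{Dtheta} and $g\le G$ give $\log(1/\theta_S)\le CG(S)$ at every large cutting time $S$. Each $n$ has a cutting time in $[n,2n]$, and $G(2n)\le2G(n)$. Hence $\theta_n\ge e^{-CG(n)}$ for large $n$, and Theorem~\ref{exact} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fib}]
Condition (LD) holds by \eqref{LM} and \eqref{Dtheta}. We have
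\[
\log(1/v_k)\sim\tfrac{\log2}6\,k^2,\qquad\log s_k\sim k\log\tfrac{1+\sqrt5}2 .
\]
Let $B=\log2/(6\log^2\frac{1+\sqrt5}2)$. By \eqref{Dtheta}, $\log(1/\theta_n)\le(B+o(1))(\log n)^2$.

For the converse, take $\delta=\theta_n^2/C$ as in \eqref{time}, and let $k$ be least with $av_k^2<\delta/2$. Consider a block of the first kind in Lemma~\ref{blocks}, for a return at any scale in $[\delta,\delta_1]$. If $t_i>s_k$, then monotonicity forces $|y|\le z_k$. This gives $|f^{s_k}(y)|\le v_k$ and $d(f^{s_k}(y))<\delta/2$, which is excluded. So $\gamma_i\ge t_i/s_k$ for all blocks, and $\lambda(\delta)\ge b/s_k$.

By \eqref{time}, $n\le Cs_k\log(1/\delta)\le Ck^2s_k$. By the minimality of $k$, $\theta_n\le Cv_{k-1}$. Together these give $\log(1/\theta_n)\ge(B-o(1))(\log n)^2$. Thus $\chi=0$ and $\log\theta_{2n}\sim\log\theta_n$, and Theorem~\ref{exact} applies.
\end{proof}

\begin{thebibliography}{BRSS}

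\bibitem[BB]{BB} K. Brucks and H. Bruin, \emph{Topics from one-dimensional dynamics}, London Math. Soc. Student Texts 62, Cambridge University Press, 2004.

\bibitem[BLS]{BLS} H. Bruin, S. Luzzatto and S. van Strien, \emph{Decay of correlations in one-dimensional dynamics}, Ann. Sci. \'Ecole Norm. Sup. 36 (2003), 621--646.

\bibitem[BRSS]{BRSS} H. Bruin, J. Rivera-Letelier, W. Shen and S. van Strien, \emph{Large derivatives, backward contraction and invariant densities for interval maps}, Invent. Math. 172 (2008), 509--533.

\bibitem[Ce]{Ce} S. Cederwall, \emph{Invariant measures and correlation decay for S-multimodal interval maps}, Ph.D. thesis, Imperial College London.

\bibitem[GRS]{GRS} I. Gelfand, D. Raikov and G. Shilov, \emph{Commutative normed rings}, Chelsea, 1964.

\bibitem[Go]{Go} S. Gou\"ezel, \emph{Sharp polynomial estimates for the decay of correlations}, Israel J. Math. 139 (2004), 29--65.

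\bibitem[GS]{GS} J. Graczyk and S. Smirnov, \emph{Collet, Eckmann and H\"older}, Invent. Math. 133 (1998), 69--96.

\bibitem[HK]{HK} F. Hofbauer and G. Keller, \emph{Quadratic maps without asymptotic measure}, Comm. Math. Phys. 127 (1990), 319--337.

\bibitem[LM]{LM} M. Lyubich and J. Milnor, \emph{The Fibonacci unimodal map}, J. Amer. Math. Soc. 6 (1993), 425--457.

\bibitem[Ma]{Ma} R. Ma\~n\'e, \emph{Hyperbolicity, sinks and measure in one dimensional dynamics}, Comm. Math. Phys. 100 (1985), 495--524.

\bibitem[NS]{NS} T. Nowicki and D. Sands, \emph{Non-uniform hyperbolicity and universal bounds for S-unimodal maps}, Invent. Math. 132 (1998), 633--680.

\bibitem[PR]{PR} F. Przytycki and J. Rivera-Letelier, \emph{Statistical properties of topological Collet--Eckmann maps}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 135--178.

\bibitem[RL]{RL} J. Rivera-Letelier, \emph{Asymptotic expansion of smooth interval maps}, Ast\'erisque 416 (2020), 33--63.

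\bibitem[RS]{RS} J. Rivera-Letelier and W. Shen, \emph{Statistical properties of one-dimensional maps under weak hyperbolicity assumptions}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014), 1027--1083.

\bibitem[Sa]{Sa} O. Sarig, \emph{Subexponential decay of correlations}, Invent. Math. 150 (2002), 629--653.

\bibitem[Sh]{Sh} W. Shen, \emph{On stochastic stability of non-uniformly expanding interval maps}, Proc. London Math. Soc. 107 (2013), 1091--1134.

\bibitem[Y]{Y} L.-S. Young, \emph{Recurrence times and rates of mixing}, Israel J. Math. 110 (1999), 153--188.

\end{thebibliography}

\end{document}
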